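# The cascade, helper, interference and relay problems are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Permuter and Weissman gave single-letter rate–distortion regions for the three-node cascade and triangular networks when the first two nodes share the side information. We prove that no computable characterization exists for general side information. The same holds for lossy source coding with one helper, for the sum capacity of the two-user interference channel, and for the capacity of the relay channel. All sources and channels are finite and memoryless, with rational probabilities. In particular, none of these problems has a single-letter or finite-letter solution with computable cardinality bounds. The proof is a reduction from the subgroup tests of Bowen, Chapman, Lubotzky and Vidick.

## 1. Introduction

### 1.1 Results

Alphabets are finite, sources are i.i.d., channels are memoryless, and logarithms are binary. We consider four standard problems.

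- **Cascade.** An encoder observes $X^n$ and sends $M_1$ at rate $R_1$ to User 1. User 1 observes $Y^n$ and sends $M_2$ at rate $R_2$ to User 2. User 2 observes $Z^n$ and reconstructs $X^n$ with expected distortion at most $\delta$ under a measure $d(x,\hat x)$.
- **Helper.** Separate encoders observe $X^n$ and $Y^n$ and send $M_1,M_2$ at rates $R_1,R_2$. A decoder reconstructs $X^n$ with expected distortion at most $\delta$.
- **Interference.** Two senders communicate independent messages to their own receivers over $p(y_1,y_2|x_1,x_2)$.
- **Relay.** A sender communicates over $p(y,y_r|x,x_r)$. The relay's input is a function of its past observations.

An *instance* consists of rational problem data and a rational operating point: a triple $(R_1,R_2,\delta)$, a sum rate, or a rate. Achievability has its usual asymptotic meaning, so achievable sets are closed.

**Theorem 1.** *In each of the four problems, the set of instances that are not achievable is not recursively enumerable. This holds even for $\{0,1\}$-valued distortion measures, and even for deterministic interference channels in which $Y_2$ depends only on $X_2$.*

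The theorem extends to the triangular network, whose slice at direct-link rate zero is the cascade. It also extends to two-encoder (Berger–Tung) source coding, which contains the helper problem.

Define a *finite-letter characterization* to be an algorithm that turns an instance into a finite system of constraints on a probability vector, solvable exactly when the instance is achievable. The constraints are non-strict inequalities between computable continuous functions, joined by "and" and "or". This covers the usual formulas built from mutual informations, Markov chains and distortions, with any computable number of letters and any computable bounds on the auxiliary alphabets.

**Corollary 2.** *For each of the four problems:*

1. *Achievability is undecidable, and there is no finite-letter characterization.*
2. *No algorithm computes the optimal distortion, sum capacity or capacity to a prescribed precision. The two channel quantities cannot even be computed to within one bit.*
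3. *No sound, effectively axiomatized theory proves every true statement "this instance is not achievable".*

*Proof.* Each of these would let us enumerate the non-achievable instances. A finite-letter system can be written as $F(p)\ge0$ with $F$ computable and continuous on a simplex, and the condition $\max F<0$ is semidecidable. For the one-bit claim, $k$ parallel copies of a channel multiply its capacity by $k$. ∎

### 1.2 Previous work

Yamamoto [2] solved the cascade without side information. Bounds with side information at the users appear in [3, 4]. Permuter and Weissman [1] solved the case of common side information at the first two nodes. Chia, Permuter and Weissman [5] added degraded side information at the last node.

For the other problems, special classes are solved and particular formulas have been refuted.

- The helper bound of Berger et al. [6] is not tight [7]. Chen, Sun and Xu [8] solved the two-encoder problem at low distortion under regularity assumptions.
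- El Gamal and Costa [9] solved a class of deterministic interference channels. The Han–Kobayashi region is not tight in general [10].
- Cover and El Gamal [11] solved degraded relay channels. A recently proposed general formula was refuted by Shiu [12].

These results leave open whether some other formula works. Körner [13] raised the general question of what single-letterization means and whether it is always possible.

Uncomputability was known for channels *with memory* [14, 15], and Agarwal [16] deduced that certain finite-letter formulas cannot exist for them. Undecidability was also known for network coding and entropic problems in which the *number of nodes or variables is unbounded* [17, 18]. Li [19] expressed general capacity regions by first-order formulas with unbounded auxiliary variables, which do not yield algorithms. To my knowledge, Theorem 1 is the first uncomputability result for a fixed classical network with finite memoryless sources or channels.

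### 1.3 Method and tools

Consider a memory $B$ that stores data $A$. Each random query $S$ into the data must be answered by reading a set $T$ of equally many cells. We prove that this essentially forces $T=\pi(S)$ for one fixed bijection $\pi$. A per-letter restriction on $(S,T)$ then makes $\pi$ describe permutations of the time indices that pass a prescribed local test. Whether such permutations exist is undecidable. Sections 2–4 establish this, and Sections 5–7 embed it in the four problems.

Besides Theorem 3 below, we use three standard facts.

- **Friedgut–Kalai–Naor (FKN) [23].** If $f:\{\pm1\}^N\to\{\pm1\}$ has Fourier weight $1-\epsilon$ on level one, then $f$ differs from some $\pm x_i$ with probability $O(\epsilon)$.
- **Marton's coupling [24].** A variable on $\mathcal R^n$ with entropy $n\log|\mathcal R|-\Delta$ can be coupled with a uniform one so that they differ in at most $\sqrt{n\Delta}$ coordinates on average.
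- **Shearer's inequality [25].** Let $X=(X_{i,l})_{i\le n,\,l\le\Lambda}$, and let $J\in[\Lambda]^n$ be uniform and independent of $(X,V)$. Then $H((X_{i,J_i})_i\mid J,V)\ge H(X|V)/\Lambda$.

## 2. An undecidable test

A *subgroup test* consists of finitely many generators, a finite set $\mathcal W$ of words in the free group on them, and a family $\mathcal F$ of subsets of $\mathcal W$. In a right action on a nonempty finite set, a point $v$ *passes* if $\{w\in\mathcal W:vw=v\}\in\mathcal F$.

**Theorem 3** (Bowen–Chapman–Lubotzky–Vidick [20, Theorems 7.3 and 7.4]; Bowen–Chapman–Vidick [21]). *From a Turing machine one can compute a subgroup test with the following properties. If the machine halts, all points pass in some finite action. Otherwise, the fraction of passing points is bounded away from 1 over all finite actions.*

Their tests are distributions over finitely many such conditions. We take the conjunction of the conditions of positive probability. Their theorem builds on $\mathrm{MIP}^*=\mathrm{RE}$ [22].

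To respect causality in the relay channel, we need all words to have the same length. A *graded test* consists of an alphabet $\Sigma$, an integer $r\ge2$, and a family $\mathcal P$ of partitions of $\Sigma^r$. Let each letter permute a nonempty finite set $V$. A point $v$ passes if the partition of $\Sigma^r$ according to the value of $vw$ belongs to $\mathcal P$. Let $\mathrm{val}$ be the supremum of the passing fraction. Call $V$ *perfect* if all its points pass.

**Lemma 4.** *From a Turing machine one can compute a graded test that has a perfect $V$ if the machine halts, and has $\mathrm{val}<1$ otherwise.*

*Proof.* Start from Theorem 3. Let $\Sigma$ contain letters $s,\bar s$ for each generator $s$, and one more letter $z$. Let $r\ge2$ bound the word lengths. Obtain $w^+\in\Sigma^r$ from $w\in\mathcal W$ by writing $\bar s$ for $s^{-1}$ and appending copies of $z$. Accept a partition $\sim$ if, for all $\sigma$ and $s$,
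$$\sigma z^{r-1}\sim z\sigma z^{r-2},\qquad s\bar s z^{r-2}\sim z^r,\qquad \{w:w^+\sim z^r\}\in\mathcal F.$$
If the machine halts, take $z=\mathrm{id}$ and $\bar s=s^{-1}$.

Conversely, suppose a fraction $\epsilon$ of the points fail. Write $\approx$ for agreement of permutations outside an $O(\epsilon)$ fraction. This relation respects products and inverses. We have $\sigma z\approx z\sigma$ and $s\bar s\approx z^2$. Put $s_*=sz^{-1}$, so that $s_*^{-1}\approx\bar sz^{-1}$. The word $w$ evaluated at the $s_*$ is then $\approx w^+z^{-r}$. Hence the $s_*$ pass the original test on a fraction $1-O(\epsilon)$. ∎

Fix such a test. We assume $\mathcal P\neq\emptyset$, since otherwise the machine evidently does not halt. From now on, constants in $O(\cdot)$ depend only on the test.

For each of the four problems we will compute a list of instances with two properties.

- **Completeness.** If a perfect $V$ exists, all listed instances are achievable.
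- **Soundness.** If all listed instances are achievable, then $\mathrm{val}=1$.

The machine then fails to halt exactly when some listed instance is not achievable. Non-halting is not recursively enumerable, so this proves Theorem 1.

## 3. Queries and probes

Put $q=|\Sigma|^{2r}$. A *label* is a pair (tag, colour) in $[q]^2$. A *table* assigns a label to each word of length at most $r$. A *summary* assigns a label to each word of length less than $r$. Identify the summaries with the integers $1,\dots,\mu$.

Put $K_0=4\mu+2|\Sigma|$. Take disjoint sets $P_\sigma^+,P_\sigma^-$ for $\sigma\in\Sigma$, called *ports*, with pairwise distinct sizes in $[K_0,2K_0)$. Identify their union with $[K]$, and write $P_\sigma=P_\sigma^+\cup P_\sigma^-$.

A *seed* $\tau$ consists of a tag $x\in[q]$ and an ordering of each port. Let $\rho$ be the logarithm of the number of seeds.

An *action* $\alpha$ consists of a colour $c\in[q]$ and a *probe set* $T\subset[K]$ such that
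$$|T\cap P_\sigma^+|=2u_\sigma,\qquad |T\cap P_\sigma^-|=2(\mu+1-u_\sigma)$$
for some summaries $u_\sigma$. An action and a seed define a table by
$$t(\emptyset)=(x,c),\qquad t(\sigma w)=u_\sigma(w).$$
The action is *valid* if:

- the partition of $\Sigma^r$ by colour belongs to $\mathcal P$;
- words in $\Sigma^r$ with equal colours have equal tags.

Validity does not depend on the seed, and valid actions exist.

A *control* is a pair $(\alpha,\tau)$ with $\alpha$ valid. Let $\mathcal C$ be the set of controls. Let $u$ be the summary obtained by restricting the control's table. The control's *query set* $S\subset[K]$ consists, for each $\sigma$, of the first $2u$ elements of $P_\sigma^+$ and the first $2(\mu+1-u)$ elements of $P_\sigma^-$, in the seed's orderings. Thus
$$|S|=|T|=m:=2|\Sigma|(\mu+1).$$

For block length $n$, call the time indices *sites*. Let $\Omega,\Omega'$ be disjoint copies of $[n]\times[K]$, and put $N=nK$. A control sequence defines sets $S\subset\Omega$ and $T\subset\Omega'$, each of size $mn$.

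**Honest controls.** Suppose $V$ is perfect, and use $V$ as the set of sites. Greedy colouring gives $c:V\to[q]$ that is injective on every set $v\Sigma^r$. Given any seeds, set $t_v(w)=(x_{vw},c_{vw})$. These tables determine the sets $S_v$. Define
$$T_v\cap P_\sigma=S_{v\sigma}\cap P_\sigma. \tag{1}$$
The resulting actions are valid and have the tables $t_v$. For all seeds we have $T=\pi_0(S)$, where $\pi_0(v\sigma,k)=(v,k)$ for $k\in P_\sigma$. We write $\pi_0A$ for the array $A$ rearranged by $\pi_0$.

The next theorem is the converse, and applies to arbitrary nonlinear codes. Let $\mathbb A=\mathbb F_2^L$. Subarrays such as $A_S$ are listed in increasing order of index.

**Theorem 5.** *Let $U$, $C\in\mathcal C^n$, $A\in\mathbb A^\Omega$ and $B\in\mathbb A^{\Omega'}$ be finite random variables with any joint law. Let $\tau,S,T$ be the seeds, queries and probes of $C$. Put*
$$\begin{aligned}\Delta_1&=H(A_S\mid B_T,C,U),\\ \Delta_2&=(K-m)nL-H(A\mid A_S,C,U),\\ \Delta_3&=n\rho-H(\tau\mid A,B,U).\end{aligned}$$
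*Then*
$$1-\mathrm{val}=O\!\left(\frac1L+\frac{\Delta_1+\Delta_2}{nL}+\sqrt{\frac{\Delta_3}{n}}\right).$$

## 4. Proof of Theorem 5

Call a nonnegative, nondecreasing function $h$ on the subsets of $\Omega\cup\Omega'$ an *$\eta$-polymatroid* if
$$h(X\cup Y)+h(X\cap Y)\le h(X)+h(Y)+\eta,\qquad h(X)\le|X|+\eta. \tag{2}$$
These conditions imply
$$|h(X)-h(Y)|\le|X\triangle Y|+2\eta. \tag{3}$$

### 4.1 Rigidity

**Lemma 6.** *Let $h$ be an $\eta$-polymatroid with $h(\Omega),h(\Omega')\ge N-\eta$. For $E\subset\Omega$ and $F\subset\Omega'$, put*
$$\lambda(E,F)=2h(E\cup F)-|E|-|F|+6\eta.$$
*Suppose that $\theta\ge\eta$ and that $\mathbb E\min_F\lambda(E,F)\le\theta$ for a uniformly random $E$. Then there is a bijection $\pi:\Omega\to\Omega'$ such that, for all $E_0,F_0$,*
$$|\pi(E_0)\triangle F_0|\le5\lambda(E_0,F_0)+O(\theta).$$

*Proof.* By (3), $h(E)\ge|E|-3\eta$ and $h(F)\ge|F|-3\eta$. Hence
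$$\lambda(E,F)\ge\big||E|-|F|\big|. \tag{4}$$
By (2),
$$\lambda(E\cup E',F\cup F')+\lambda(E\cap E',F\cap F')\le\lambda(E,F)+\lambda(E',F')+2\eta. \tag{5}$$
Together these give
$$\big||E\triangle E'|-|F\triangle F'|\big|\le\lambda(E,F)+\lambda(E',F')+2\eta. \tag{6}$$

Let $\Phi(E)$ minimize $\lambda(E,\cdot)$. For $b\in\Omega'$, let $f_b(E)=\pm1$ record whether $b\in\Phi(E)$. Let $w_k$ be the total level-$k$ Fourier weight of the functions $f_b$, so that $\sum_kw_k=N$.

Apply (6) to uniform sets $E,E'$ whose coordinate pairs are independent with correlation $t$. Since $\sum_bf_b(E)f_b(E')=N-2|\Phi(E)\triangle\Phi(E')|$, we obtain
$$\Big|\sum_kw_kt^k-tN\Big|\le8\theta.$$
Taking $t=0$ gives $w_0\le8\theta$. Taking $t=1/2$ gives $w_0+w_1/2+(N-w_1)/4\ge N/2-8\theta$. Thus $N-w_1\le64\theta$.

By FKN, each $f_b$ is close to a signed coordinate $g(b)\in\Omega$, and the error probabilities sum to $O(\theta)$. Fix $E_0$, let $E$ be uniform, and put $E'=E\triangle E_0$. The set $E'$ is also uniform, and the signs cancel, so
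$$\mathbb E\,\big|\Phi(E)\triangle\Phi(E')\triangle g^{-1}(E_0)\big|=O(\theta). \tag{7}$$
By (6) and (7), $|g^{-1}(E_0)|=|E_0|+O(\theta)$. Taking $E_0=\Omega\setminus g(\Omega')$ shows that $g$ misses only $O(\theta)$ points. Change $g$ at $O(\theta)$ points to make it a bijection, and let $\pi$ be its inverse. Then (7) holds with $\pi(E_0)$ in place of $g^{-1}(E_0)$.

Finally, $E\cup E_0=E'\cup E_0$. Apply (6) to the pairs $(E\cup E_0,\Phi(E)\cup F_0)$ and $(E'\cup E_0,\Phi(E')\cup F_0)$, and bound their $\lambda$-values by (4) and (5). This gives
$$\mathbb E\,\big|(\Phi(E)\triangle\Phi(E'))\setminus F_0\big|\le2\lambda(E_0,F_0)+O(\theta).$$
By (7), the same bound holds for $|\pi(E_0)\setminus F_0|$. By (4), the sizes of $\pi(E_0)$ and $F_0$ differ by at most $\lambda(E_0,F_0)$. The claim follows. ∎

### 4.2 Recovering the permutations

For a control sequence $C$, define
$$e(C)=\big[h(S\cup T)-h(T)\big]+\big[N-mn-h(\Omega)+h(S)+2\eta\big].$$
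Both brackets are nonnegative.

**Lemma 7.** *Let $h$ be a fixed $\eta$-polymatroid, and let $C$ be a random control sequence whose seed sequence is uniform. Then $n(1-\mathrm{val})=O(\theta)$, where $\theta=\eta+\mathbb Ee(C)$.*

*Proof.* Any jointly distributed seed sequences, each uniform, can be extended to control sequences that each have the law of $C$. To do so, draw the actions from their conditional law given the seed sequence. We use this in Steps 1 and 2.

*Step 1: both sides have almost full rank.* Reversing every ordering gives a copy $C'$ with $S\cap S'=\emptyset$, because ports have size at least $4\mu$. By (2) and (3),
$$h(\Omega)\le h(S)+h(S')+N-2mn+3\eta.$$
Substitute $h(S)\le h(\Omega)-N+mn+e(C)$ and the same bound for $S'$. Taking expectations gives $h(\Omega)\ge N-O(\theta)$.

Rotating every ordering by $0,\dots,K-1$ places gives $K$ copies whose queries cover $\Omega$. By (2), adding $S$ to a set that contains $T$ increases $h$ by at most $e(C)+\eta$. Hence $h(\Omega\cup\Omega')\le h(\Omega')+O(\theta)$, and so $h(\Omega')\ge N-O(\theta)$.

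We may therefore define $\lambda$ as in Lemma 6, with an enlarged parameter $\eta'=O(\theta)$. Inequalities (4) and (5) hold with $\eta'$, and $\mathbb E\lambda(S,T)=O(\theta)$.

*Step 2: a random set has a match.* Let $P$ be a port and $J\subset P$. Call a list of $K$ pairs of orderings of $P$ *adapted to $J$* if, for all choices of prefix lengths in $[2,2\mu]$, intersecting the two prefixes in each pair and taking the union gives $J$. Such lists exist. Indeed, two orderings can have disjoint first $2\mu$ elements, or can share among these only a prescribed first element.

Choose $E\subset\Omega$ uniformly. Independently for each port $P$ at each site, choose a uniform list adapted to $E\cap P$. By symmetry, every ordering in the list is uniform. Adding uniform tags gives $2K$ uniform seed sequences. Their extensions satisfy
$$E=\bigcup_{k\le K}(S^k\cap\tilde S^k).$$
Put $F=\bigcup_k(T^k\cap\tilde T^k)$. By (4) and (5), $\mathbb E\lambda(E,F)=O(\theta)$. Lemma 6 now gives a fixed bijection $\pi$ with
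$$\mathbb E|\pi(S)\triangle T|=O(\theta). \tag{8}$$

*Step 3: $\pi$ respects ports.* Call a port $P'\subset\Omega'$ *bad* if $J=\pi^{-1}(P')$ is not a union of ports. Some port then meets $J$ in a nonempty proper subset.

Order that port so that its first pair of elements has exactly one member in $J$, and each of its next $\mu-1$ pairs has zero or two. Order every other port that meets $J$ so that each of its first $\mu$ pairs has zero or two members in $J$. This is possible because ports have size at least $2\mu+2$.

These orderings occur with probability at least $(K!)^{-K}$. When they occur, $|S\cap J|$ is odd whatever the actions are, while $|T\cap P'|$ is even. By (8), only $O(\theta)$ ports are bad.

Port sizes are distinct and lie in $[K_0,2K_0)$. So a port that is not bad is the image of a single port of the same type. Define $v\sigma=v'$ when $\pi$ maps $P_\sigma^+$ at site $v'$ onto $P_\sigma^+$ at site $v$. Extend these partial injections to permutations of $[n]$.

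*Step 4: most sites pass.* Call $(v,\sigma)$ *consistent* if the summary $u_\sigma$ at $v$ equals the summary $u$ at $v\sigma$. Summaries are encoded by cardinalities. By (8) and Step 3, the expected number of inconsistent pairs is $O(\theta)$.

Call $v$ *good* if $(vw,\sigma)$ is consistent for all $\sigma$ and all $|w|<r$. The expected number of sites that are not good is $O(\theta)$. At a good site, induction along the word gives $t_v(w)=t_{vw}(\emptyset)$ for $w\in\Sigma^r$.

For each $v$, the distinct sites in $v\Sigma^r$ have distinct tags with probability at least $1/2$. Suppose this happens and $v$ is good. Words with equal endpoints have equal colours. Words with equal colours have equal tags, by validity, and hence equal endpoints. So the partition by endpoints equals the partition by colours, which lies in $\mathcal P$.

Thus a site that fails the test is not good with probability at least $1/2$. Only $O(\theta)$ sites can fail. ∎

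### 4.3 From entropy to a set function

We use a pointwise form of Shannon's inequalities, analogous to their form for Kolmogorov complexity [26]. Put $D=(A,B)$. For each value $(u,d)$ of $(U,D)$ of positive probability, define
$$h(X)=-\tfrac1L\log\Pr(D_X=d_X\mid U=u).$$
This function is nonnegative and nondecreasing. Let $\eta=\eta(u,d)\ge0$ be the least number for which (2) holds. Direct summation gives
$$\mathbb E\,2^{L[h(X\cup Y)+h(X\cap Y)-h(X)-h(Y)]}\le1,\qquad\mathbb E\,2^{L[h(X)-|X|]}\le1.$$
There are at most $2^{5N}$ such expressions, so $\mathbb E2^{L\eta}\le2^{5N}$. By Jensen's inequality, $\mathbb E\eta\le5N/L$.

For any set $X(C)$ determined by $C$,
$$0\le L\,\mathbb Eh(X(C))-H(D_{X(C)}\mid C,U)\le I(C;D\mid U)=O(n).$$
Indeed, the middle expression is the average relative entropy between the laws of $D_{X(c)}$ given $(c,u)$ and given $u$. The upper bound is data processing. It follows that
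$$\mathbb Ee(C)\le(\Delta_1+\Delta_2)/L+O(n/L). \tag{9}$$

Now condition on $(U,D)=(u,d)$, which fixes $h$. Let $\Delta_3(u,d)=n\rho-H(\tau\mid u,d)$. Use Marton's coupling to replace the seeds by uniform ones, keeping the actions. By (3), changing $k$ sites changes $e$ by $O(k+\eta)$. Lemma 7 gives
$$n(1-\mathrm{val})=O\Big(\eta(u,d)+\mathbb E[e(C)\mid u,d]+\sqrt{n\Delta_3(u,d)}\Big).$$
Average over $(u,d)$, and use (9) and Jensen's inequality. This proves Theorem 5. ∎

## 5. The interference channel

For each $L$, define a channel as follows. Sender 1 inputs a control and $f\in\mathbb A^m$. Sender 2 inputs $a,b\in\mathbb A^K$. The outputs are
$$Y_1=(\tau,\ b_T,\ f+a_S),\qquad Y_2=a.$$
List, for all $L$, all nonnegative rational sum rates below $\rho+(K+m)L$.

**Completeness.** Use block length $|V|$. Sender 2's message is $A$, and it sets $B=\pi_0A$. Sender 1's message is $(\tau,F)$, and it uses honest controls. Receiver 1 computes the controls from $\tau$, obtains $A_S$ from $B_T$, and recovers $F$. The rates $(\rho+mL,\,KL)$ are achieved with zero error.

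**Soundness.** Fix $L$. By Fano's inequality, there are independent input blocks for which
$$\Delta:=n(\rho+(K+m)L)-I(X_1^n;Y_1^n)-I(X_2^n;Y_2^n)$$
is an arbitrarily small multiple of $n$. Take $U$ constant. Independence of the inputs gives
$$\begin{aligned}I(X_1^n;Y_1^n)&\le H(\tau)+H(B_T)+mnL-H(A_S,B_T|C),\\ I(X_2^n;Y_2^n)&=H(A_S|C)+H(A|A_S,C).\end{aligned}$$
Therefore
$$\Delta\ge\Delta_2+\Delta_3+[mnL-H(B_T)]+H(B_T|A_S,C),$$
and all four terms are nonnegative. Moreover,
$$\Delta_1=H(A_S|C)+H(B_T|A_S,C)-H(B_T|C)\le\Delta+H(C)\le\Delta+O(n).$$
Theorem 5 gives $1-\mathrm{val}=O(1/L)$. Since $L$ is arbitrary, $\mathrm{val}=1$. ∎

## 6. The relay channel

The sender inputs $a,b\in\mathbb A^K$ and $f\in\mathbb A^{4m}$. The relay inputs a valid action $\alpha$ and $p\in\mathbb A^{4m}$. The channel independently draws a uniform seed $\tau$ and a uniform function $\Pi:\mathbb A^m\to\mathbb A^{4m}$. With $S,T$ determined by $(\alpha,\tau)$, the outputs are
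$$Y_r=(\tau,\ b_T,\ \Pi),\qquad Y=(a,\ f+\Pi(a_S),\ p).$$
List the rate $(K+4m)L$ for each $L$.

**Completeness.** Divide time into successive layers, each a copy of $V$. At site $v$ of layer $k$, use the table whose entry at $w$ has colour $c_{vw}$ and the tag of site $vw$ in layer $k-|w|$. Use fixed fictitious seeds before the first layer. Define the probes in layer $k$ by (1) from the queries in layer $k-1$. These actions are valid and depend only on earlier layers.

The sender puts its message in $A$ and $F$. It sets $B$ in layer $k+1$ equal to $\pi_0A$ from layer $k$. After layer $k+1$, the relay knows the values $\Pi(A_S)$ of layer $k$. It sends them as $p$ in layer $k+2$. The receiver recovers $(A,F)$ in all but the last two layers.

**Soundness.** By Fano's inequality, there is a deterministic code with message $M$ and $I(M;Y^n)\ge n(K+4m)L-n$. Put $Z_i=\Pi_i(A_{i,S_i})$. Each $Z_i$ is uniform given $M$ and the past. Hence $H(Y^n|M)=4mnL+H(P|Z,M)$, and
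$$I(M;Y^n)\le H(A)+I(P;Z,M|A).$$
It follows that
$$H(A)\ge nKL-n,\qquad I(P;Z,M|A)\ge4mnL-n. \tag{10}$$
Take $U$ constant. The seeds are independent of $M$, so $\Delta_3=0$. The first bound in (10) gives $\Delta_2=O(n)$ and $H(A_S|C)\ge mnL-O(n)$. It remains to bound $\Delta_1$.

Let $Q=(C,B_T)$. Fixing $Q$ fixes the seeds and imposes two separate conditions. The message must produce the given probe values. The functions $\Pi$ must make the relay, fed those values, choose the given actions. Thus $M$ and $\Pi$ are independent given $Q$. Since $P$ is a function of $(Q,\Pi)$,
$$I(P;Z,M|A)\le H(Q|A)+I(P;Z|M,Q). \tag{11}$$
The first term satisfies
$$H(Q|A)\le H(C)+\Delta_1+H(B_T|C)-H(A_S|C)\le\Delta_1+O(n). \tag{12}$$

For the second term, fix an order on all entries $\Pi_i(y)$. Conditionally on a value of $Q$, define
$$u_{i,y}=1-\frac{H(\Pi_i(y)\mid P,\text{ earlier entries})}{4mL},\qquad p_{i,y}=\Pr(A_{i,S_i}=y),\qquad p_i^*=\max_yp_{i,y}.$$
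The chain rule and conditional independence give
$$I(P;Z|M,Q)\le4mL\,\mathbb E\sum_{i,y}p_{i,y}u_{i,y}.$$
Since $I(\Pi;Q)\le I(\Pi;C,M)\le H(C)$, we also have
$$4mL\,\mathbb E\sum_{i,y}u_{i,y}=I(\Pi;P,Q)\le4mnL+O(n).$$
Now $pu\le u/2+(p-\frac12)^+$ for $u\in[0,1]$, and $\sum_y(p_{i,y}-\frac12)^+\le p_i^*/2$. Fano's inequality gives $\Delta_1\le n+mL\,\mathbb E\sum_i(1-p_i^*)$. Combining these facts,
$$I(P;Z|M,Q)\le4mnL-2\Delta_1+O(n). \tag{13}$$
Equations (10)–(13) yield $\Delta_1=O(n)$. Theorem 5 gives $1-\mathrm{val}=O(1/L)$ for every $L$, so $\mathrm{val}=1$. ∎

## 7. The cascade and helper problems

Here there is only one decoder, and there is no channel input with which to choose a probe. We use encryption to let the decoder open one probe per site. We use short polynomial fingerprints to certify that $B$ is essentially determined by $A$, the probed cells and the encoder's description.

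### 7.1 Fingerprints

Let $\ell\ge2$, $L=\ell^2$ and $\mathbb F=\mathrm{GF}(2^\ell)$. View each symbol of $\mathbb A$ as a polynomial over $\mathbb F$ of degree less than $\ell$.

An *extended control* $g$ consists of a control, a point $\psi\in\mathbb F$, and points $\psi'_\sigma\in\mathbb F$ for $\sigma\in\Sigma$. Let $\Gamma$ be the set of extended controls, and put $\xi(g)=(\tau,\psi)$. Define
$$\varphi_g(a,b)=(b_T,\ a(\psi')),\qquad\omega_g(a,b)=(a_S,\ b(\psi)).$$
Here $b(\psi)$ evaluates all $K$ symbols of $b$ at $\psi$, and $a(\psi')$ evaluates the symbols in $P_\sigma$ at $\psi'_\sigma$. Both $\varphi_g$ and $\omega_g$ have $\beta=mL+K\ell$ bits. For sequences, we apply these maps site by site and abbreviate $\varphi_G=\varphi_G(D)$ and $\omega_G=\omega_G(D)$.

**Lemma 8.** *Suppose that $U$, $G\in\Gamma^n$ and $D=(A,B)$ satisfy the following, for some $0\le\epsilon\le1$:*

- (a) $H(\xi(G)|D,U)\ge n(\rho+\ell-\epsilon)$;
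- (b) $I(D;G|U)\le n$;
- (c) $H(\omega_G|U,G,\varphi_G)\le n$;
- (d) $H(D|U,G,\varphi_G)\ge n(KL-\beta-3)$.

*Then $1-\mathrm{val}=O(1/\ell+\sqrt\epsilon)$.*

*Proof.* Let $C$ be the control sequence in $G$. Condition (a) gives $\Delta_3\le\epsilon n$. The evaluation points and fingerprints occupy $O(n\ell)$ bits, so (c) gives $\Delta_1=O(n\ell)$.

Put $W=(U,C,A,B_T)$. We claim that $H(B|W)=O(n\ell)$. Conditions (b) and (c) give $I(B;G|W)\le n$ and $H(B(\psi)|W,G)\le n$. Draw $\ell$ conditionally independent copies $G^1,\dots,G^\ell$ of $G$ given $(W,B)$. Then $I(B;G^1,\dots,G^\ell|W)\le\ell n$. Polynomial interpolation gives
$$H(B|W)\le2\ell n+K\ell\,\mathbb E\nu,$$
where $\nu$ counts the pairs $(i,k)$ for which $\psi_i^k$ repeats an earlier point at site $i$.

Put $d_i=\ell-H(\psi_i|W,B)$. Since $H(C)=O(n)$, condition (a) gives $\sum_id_i=O(n)$. A variable on $\mathbb F$ with entropy $\ell-d$ falls in a given set of at most $\ell$ points with probability at most $(d+1)/(\ell-\log\ell)$. Hence
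$$\mathbb E\nu\le\frac{\ell}{\ell-\log\ell}\sum_i(d_i+1)=O(n),$$
which proves the claim.

Finally, (d) gives
$$(K-m)nL-O(n\ell)\le H(D|U,C,B_T)\le\Delta_1+H(A|A_S,C,U)+H(B|W).$$
Thus $\Delta_2=O(n\ell)$, and Theorem 5 applies. ∎

### 7.2 The sources

Let $\Lambda\ge2$ be a power of two. At each site, draw the following independently and uniformly:

- data $D=(a,b)\in\mathbb A^K\times\mathbb A^K$;
- a pair $\xi=(\tau,\psi)$;
- for each $g\in\Gamma$, a *key* $\kappa_g$, which is a $3\times\Lambda$ array of $\beta$-bit strings;
- a position $(j,J)\in\mathbb Z_3\times[\Lambda]$.

Define ciphertexts $E_g=\varphi_g(D)+\kappa_g(j,J)$. Let $\vartheta_g$ be the two rows of $\kappa_g$ other than row $j$. Put
$$Y=\big(\xi,\ (\kappa_g)_{\xi(g)=\xi}\big),\qquad Z=\big(j,\ J,\ (E_g)_{g\in\Gamma}\big).$$
The two problems are specified as follows.

| | Source $X$ | Correct outputs, for any $g\in\Gamma$ | $R_1$ |
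|---|---|---|---|
| Cascade | $(D,\kappa)$ | $(g,\kappa_g,\omega_g(D))$ | $KL$ |
| Helper | $(D,Z,\vartheta)$ | $(Z,g,\vartheta_g,\omega_g(D))$ | $KL+2+\log\Lambda+\lvert\Gamma\rvert\beta$ |

The reconstruction alphabet consists of all tuples of the indicated format. Distortion is 0 for a correct output and 1 otherwise, so it depends only on $X$ and the output. In both problems,
$$R_2=3\Lambda\beta+KL+\lceil\log|\Gamma|\rceil.$$
List the point $(R_1,R_2,0)$ for every $\ell$ and $\Lambda$.

**Completeness.** Use block length $|V|$. The encoder of $X$ sends $B-\pi_0A$. In the helper problem it also sends $Z$. The node observing $Y$ forms the honest controls and sets $\psi'_{v\sigma,\sigma}=\psi_v$, obtaining $G$. It sends $(G,\kappa_G)$, and in the cascade it also forwards $B-\pi_0A$.

The decoder decrypts $\varphi_G$. It obtains $A_S$ from $B_T$, and $B(\psi)$ from $A(\psi')$ by linearity of evaluation. The distortion is zero.

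### 7.3 Soundness

Fix $\ell$. For large $\Lambda$, take a deterministic code with rates at most $R_i+\frac12$ and distortion at most $1/\Lambda$. Constants in $O_\ell$ may depend on $\ell$. In this section, $o(n)$ denotes $n$ times a quantity that tends to zero as $\Lambda\to\infty$, uniformly in $n$ and in the code. We verify the hypotheses of Lemma 8, with
$$U=(M_1,\kappa)\ \text{ in the cascade},\qquad U=(M_1,Z,\vartheta)\ \text{ in the helper problem}.$$

**A second run.** We use a conditional copy, as in the Zhang–Yeung argument [27]. Run the code again with the same $\xi$ and $\kappa$. Replace $j$ by $j+1$ at every site, $J$ by a fresh uniform $J'$, and $D$ by a copy $D'$. In the helper problem, $D'$ is fresh and uniform. In the cascade, $D'$ is drawn afresh from the law of $D$ given $(M_1,\kappa)$.

The second run has the correct source law and the same message $M_2$. Let $\hat G$ and $G$ be the index sequences output in the first and second runs, respectively.

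**Only one key per site is revealed.** We use the following counting fact. If $W$ selects a subset of a family of independent uniform bits, then the entropy of the selected bits given $W$ is at least their expected number minus $H(W)$. To see this, bound the entropy of the remaining bits by their number.

Consider the rows other than $j$ of $\kappa_{\hat G}$, together with the rows other than $j+1$ of $\kappa_G$. These are three distinct rows at a site where $G_i=\hat G_i$, and four at any other site.

In each run, the decoder's input consists of $M_2$ and $O_\ell(n\log\Lambda)$ further bits. By Fano's inequality, the rows under consideration have entropy $O_\ell(n\log\Lambda)$ given $(M_2,j,G,\hat G)$. But $H(M_2,j,G,\hat G)\le3\Lambda\beta n+O_\ell(n)$. The counting fact gives
$$\mathbb E\#\{i:G_i\ne\hat G_i\}=O_\ell(n\log\Lambda/\Lambda). \tag{14}$$
These rows include all of $\kappa_G$, except for one row at each disagreement. Therefore
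$$H(\kappa_G|M_2,G)=O_\ell(n\log\Lambda). \tag{15}$$
By (14) and Fano's inequality, we also have
$$H(\omega_G\mid\text{decoder's input in the first run})=o(n). \tag{16}$$

**Condition (a).** Given $Y$, the keys with $\xi(g)\ne\xi_i$ are uniform. The message $M_2$ is a function of $(M_1,Y)$, and $H(M_1,G)=O_\ell(n\log\Lambda)$. Apply the counting fact conditionally on $Y$, with $W=(M_1,G)$, and use (15). It shows that $\xi(G_i)\ne\xi_i$ at only $o(n)$ sites on average. Since $\xi$ is independent of $(D,U)$, condition (a) holds with $\epsilon\to0$.

**The other ciphertexts reveal almost nothing.** Let $Q$ consist of $(M_2,G,\kappa_G,j)$, together with $M_1$ in the cascade and $\vartheta$ in the helper problem. Then $J$ is independent of $(D,\kappa,Q)$. Call the keys outside $\kappa_G$ *unopened*, and let $E^\circ$ be their ciphertexts in the first run. Note that $Z$ is a function of $(Q,J,\varphi_G,E^\circ)$.

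By (15), the tuple $(D,M_2,G,\kappa_G,j)$ has entropy at most $3\Lambda\beta n+O_\ell(n\log\Lambda)$. In the cascade, this remains true after adjoining $M_1$. Given this tuple, the unopened keys therefore fall short of full entropy by $O_\ell(n\log\Lambda)$. The same bound holds for their rows $j$ after we also condition on their other rows. Shearer's inequality now gives
$$H(E^\circ|D,Q,J)\ge n(|\Gamma|-1)\beta-o(n). \tag{17}$$
Since $E^\circ$ has exactly $n(|\Gamma|-1)\beta$ bits,
$$I(D;E^\circ|Q,J,\varphi_G)=o(n). \tag{18}$$

**Conditions (b)–(d) for the cascade.** The pair $(Q,J)$ is a function of $U$ and $(\xi,D',j,J,J')$. It is therefore independent of $D$ given $U$. In particular $I(D;G|U)=0$, which gives (b).

Equations (16) and (18) give $H(\omega_G|Q,J,\varphi_G)=o(n)$. Add $U$ to the conditioning and use the conditional independence. This gives $H(\omega_G|U,G,\varphi_G)=o(n)$, and hence (c).

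Finally, $D$ is independent of $\kappa$, so
$$H(D|U,G,\varphi_G)\ge H(D)-H(M_1)-n\beta\ge n(KL-\beta-\tfrac12).$$
This gives (d).

**Conditions (b)–(d) for the helper problem.** Here $D$, $J$ and $Q$ are mutually independent, and $M_1$ is a function of $(D,Z,\vartheta)$.

Given $(D,G,j,\vartheta)$, the rows $j$ of all the keys fall short of full entropy by at most $H(G)$. Shearer's inequality gives
$$I(D;G|U)\le I(D;G,Z,\vartheta)=I(D;E|G,j,J,\vartheta)\le H(G)/\Lambda=o(n),$$
and hence (b).

By (18),
$$I(D;Q|U,G,\varphi_G)\le I(D;Q,Z|G,\varphi_G)=I(D;E^\circ|Q,J,\varphi_G)=o(n).$$
The decoder's input is a function of $(U,Q)$. So (16) and the last display give (c).

Finally, $(G,\varphi_G)$ is a function of $(U,Q)$. The decoder reconstructs $Z$, so Fano's inequality gives $H(Z|M_1,Q)=o(n)$. Using (17),
$$\begin{aligned}H(D|U,G,\varphi_G)&\ge H(D|M_1,Z,Q)\\&\ge H(D,Z|Q)-H(M_1)-o(n)\\&\ge n\big(2KL+\log\Lambda+(|\Gamma|-1)\beta-R_1-\tfrac12\big)-o(n)\\&=n(KL-\beta-\tfrac52)-o(n).\end{aligned}$$
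This gives (d).

In both problems, Lemma 8 with $\Lambda\to\infty$ gives $1-\mathrm{val}=O(1/\ell)$. Since $\ell$ is arbitrary, $\mathrm{val}=1$. This completes the proof of Theorem 1. ∎

## 8. Scope

The networks are fixed, but the alphabets grow with the Turing machine. The theorem therefore does not exclude formulas for binary, Gaussian or degraded models, and it does not exhibit a single channel whose capacity is a noncomputable real number. It also does not exclude formulas whose auxiliary alphabets have no computable bound. It says nothing about the two-receiver broadcast channel, or about the triangular coordination problem left open in [1].

## References

1. H. Permuter and T. Weissman, Cascade and triangular source coding with side information at the first two nodes, arXiv:1001.1679.
2. H. Yamamoto, Source coding theory for cascade and branching communication systems, *IEEE Trans. Inf. Theory* 27 (1981).
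3. D. Vasudevan, C. Tian and S. Diggavi, Lossy source coding for a cascade communication system with side-informations, Allerton, 2006.
4. P. Cuff, H.-I. Su and A. El Gamal, Cascade multiterminal source coding, ISIT, 2009.
5. Y.-K. Chia, H. Permuter and T. Weissman, Cascade, triangular and two way source coding with degraded side information at the second user, arXiv:1010.3726.
6. T. Berger, K. Housewright, J. Omura, S. Tung and J. Wolfowitz, An upper bound on the rate distortion function for source coding with partial side information at the decoder, *IEEE Trans. Inf. Theory* 25 (1979).
7. A. Wagner, B. Kelly and Y. Altuğ, Distributed rate-distortion with common components, *IEEE Trans. Inf. Theory* 57 (2011).
8. J. Chen, H. Sun and Y. Xu, Rate region of two-terminal source coding at low distortions, arXiv:2612.09050.
9. A. El Gamal and M. Costa, The capacity region of a class of deterministic interference channels, *IEEE Trans. Inf. Theory* 28 (1982).
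10. C. Nair, L. Xia and M. Yazdanpanah, Sub-optimality of Han–Kobayashi achievable region for interference channels, ISIT, 2015.
11. T. Cover and A. El Gamal, Capacity theorems for the relay channel, *IEEE Trans. Inf. Theory* 25 (1979).
12. C. H. M. Shiu, Counterexample to a proposed capacity characterization of the relay channel, arXiv:2609.18727.
13. J. Körner, The concept of single-letterization in information theory, in *Open Problems in Communication and Computation*, Springer, 1987.
14. D. Elkouss and D. Pérez-García, Memory effects can make the transmission capability of a communication channel uncomputable, *Nature Commun.* 9 (2018).
15. H. Boche, R. Schaefer and H. V. Poor, Shannon meets Turing: non-computability and non-approximability of the finite state channel capacity, arXiv:2008.13270.
16. M. Agarwal, Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels, preprint, 2018.
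17. C. T. Li, Undecidability of network coding, conditional information inequalities, and conditional independence implication, *IEEE Trans. Inf. Theory* 69 (2023).
18. L. Kühne and G. Yashfe, On entropic and almost multilinear representability of matroids, arXiv:2206.03465.
19. C. T. Li, First-order theory of probabilistic independence and single-letter characterizations of capacity regions, arXiv:2108.07324.
20. L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, The Aldous–Lyons conjecture I: subgroup tests, arXiv:2408.00110.
21. L. Bowen, M. Chapman and T. Vidick, The Aldous–Lyons conjecture II: undecidability, arXiv:2501.00173.
22. Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, MIP\*=RE, arXiv:2001.04383.
23. E. Friedgut, G. Kalai and A. Naor, Boolean functions whose Fourier transform is concentrated on the first two levels, *Adv. Appl. Math.* 29 (2002).
24. K. Marton, A simple proof of the blowing-up lemma, *IEEE Trans. Inf. Theory* 32 (1986).
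25. F. Chung, R. Graham, P. Frankl and J. Shearer, Some intersection theorems for ordered sets and graphs, *J. Combin. Theory A* 43 (1986).
26. D. Hammer, A. Romashchenko, A. Shen and N. Vereshchagin, Inequalities for Shannon entropy and Kolmogorov complexity, *J. Comput. Syst. Sci.* 60 (2000).
27. Z. Zhang and R. Yeung, On characterization of entropy function via information inequalities, *IEEE Trans. Inf. Theory* 44 (1998).
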